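\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\stage}[1]{\medskip\noindent\textbullet\ \textit{#1}}

\title{Typical supercritical self-affine sets have nonempty interior}
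\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_1,\ldots,A_m$ be invertible $d\times d$ matrices of norm less than $1/2$ with $\sum_i|\det A_i|>1$. Jordan, Pollicott and Simon showed in 2007 that for almost every choice of translations the associated self-affine set has positive volume. We prove that it has nonempty interior, provided that either $d=1$ or the matrices are proximal and strongly irreducible. The threshold is sharp, and the interior persists when the system is perturbed. In particular a typical self-similar subset of the line with similarity dimension greater than one contains an interval. The proof rests on an entropy estimate which shows that, for a typical system, a hole in the attractor would have to encode more information about the translations than it can hold.
\end{abstract}
\maketitle

\section{Introduction and principal results}

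Let $\I$ be a set with $m\geq2$ elements and let $(A_i)_{i\in\I}$ be invertible linear contractions of $\R^d$. Each $t=(t_i)_{i\in\I}\in(\R^d)^\I$ determines an iterated function system (IFS) $f_i^t(x)=A_ix+t_i$. Its \emph{attractor} is the unique nonempty compact set with $K_t=\bigcup_if_i^tK_t$, and such sets are called \emph{self-affine}. Their size is governed by Falconer's \emph{affinity dimension}, which depends only on $(A_i)_{i\in\I}$ and is always an upper bound for the upper box dimension of $K_t$. It exceeds $d$ exactly when
\begin{equation}\label{eq:super}
\sum_{i\in\I}|\det A_i|>1,
\end{equation}
in which case we call the system \emph{supercritical}, and it is smaller than $d$ when this sum is less than $1$. The starting point of the theory is the following result \cite{Fa,So,JPS}.

\begin{theorem}[Falconer, Solomyak, Jordan--Pollicott--Simon]\label{th:jps}
Suppose that $\|A_i\|<1/2$ for every $i$. For almost every $t$ the Hausdorff dimension of $K_t$ is the minimum of $d$ and the affinity dimension. If \eqref{eq:super} holds then $K_t$ has positive Lebesgue measure for almost every $t$.
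\end{theorem}

Call $(A_i)_{i\in\I}$ \emph{strongly irreducible} if it preserves no finite union of nonzero proper subspaces, and \emph{proximal} if some product of the $A_i$ has a simple eigenvalue whose modulus exceeds that of all the others. For separated systems with these properties, the first assertion of Theorem \ref{th:jps} was shown to hold for every $t$ by B\'ar\'any, Hochman and Rapaport \cite{BHR} when $d=2$. The case $d=3$ follows from the work of Rapaport \cite{Ra} together with the variational principle of Morris and Sert \cite{MS}. Li, Pan and Zhang \cite{LPZ} have recently used the same principle to treat Zariski-dense systems in every dimension.

The variational principle of \cite{MS} concerns affinity dimension below $d$. Above $d$ the dimension ceases to be informative, and the natural question is whether $K_t$ contains a ball. This has remained open for typical $t$ even for self-similar subsets of the line; see \cite{PeSo,FF}. It is not a formal consequence of positive measure, since there are planar self-similar sets with positive area and empty interior \cite{CJPPS}. Fourier methods give interior points when the system is far above the critical threshold:

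\begin{theorem}[Feng--Feng \cite{FF}]\label{th:ff}
Suppose that $\|A_i\|<1/2$ for every $i$. If $\sum_i\|A_i^{-1}\|^{-d}|\det A_i|>1$, or if the $A_i$ commute and $\sum_i|\det A_i|^2>1$, then $K_t$ has nonempty interior for almost every $t$.
\end{theorem}

For similarities both hypotheses say that the similarity dimension exceeds $2d$. Our main result reaches the threshold \eqref{eq:super} itself. We say that an affine IFS has \emph{stably nonempty interior} if there is a ball which lies in the attractor of every affine IFS with sufficiently close coefficients.

\begin{theorem}\label{th:main}
Let $(A_i)_{i\in\I}\in\GL_d(\R)^\I$ satisfy \eqref{eq:super} and $\max_i\|A_i\|<1/2$. If $d\geq2$, suppose also that it is proximal and strongly irreducible. Then for Lebesgue almost every $t$ the IFS $(f_i^t)_{i\in\I}$ has stably nonempty interior.
\end{theorem}

Letting the matrices vary we obtain a dichotomy for affine systems of the kind proved by Moreira and Yoccoz \cite{MY} for differences of nonlinear Cantor sets on the line.

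\begin{corollary}\label{co:dich}
Fix $d\geq1$ and $m\geq2$. Among the systems of $m$ invertible affine maps of $\R^d$ with linear parts of norm less than $1/2$ there is an open set of full Lebesgue measure on which the attractor either has upper box dimension less than $d$ or has nonempty interior.
\end{corollary}

On the line no bound on the contraction ratios is needed, and the argument also applies to projections.

\begin{theorem}\label{th:line}
Let $r_1,\ldots,r_m\in(-1,1)\setminus\{0\}$ satisfy $\sum_i|r_i|>1$.
\begin{enumerate}[(i)]
\item For all $t$ in an open subset of $\R^m$ of full measure, the attractor of $(r_ix+t_i)_{i=1}^m$ contains an interval.
\item Let $E\subset\R^D$ be the attractor of homotheties $x\mapsto r_ix+b_i$ whose images of $E$ are pairwise disjoint. For all $t$ in an open subset of $\R^D$ of full measure, the set $\{\langle t,x\rangle\colon x\in E\}$ contains an interval.
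\end{enumerate}
\end{theorem}

For example, if $C$ is a central Cantor set of dimension greater than $1/2$ then $C+sC$ contains an interval for an open, full-measure set of $s\in\R$. For general sets $E$ the conclusion of (ii) is known almost everywhere when the dimension exceeds $2$, by work of Peres and Schlag \cite{PeSc}. Our results leave open the case of reducible tuples with $d\geq2$, and they do not assert that any self-affine measure has a continuous density.

We outline the proof. A point lies in $K_t$ if it has a bounded backward orbit. We choose backward orbits at random in long blocks, and we identify an exponentially small set of bad points. It suffices to show that no starting point can force the orbit into the bad set after a fixed number of blocks. Suppose that for many $t$ some starting point $x(t)$ does so. The orbit carries a limited amount of information, so there is a scale at which it leaves the digits of $t$ undetermined. The key estimate says that undetermined digits of $t$ make the orbit behave as though uniform noise had been added at that scale. A noisy orbit cannot concentrate on the bad set, and this is a contradiction.

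Several ingredients have antecedents. The use of a recurrent set to obtain stable interior comes from the blenders of Bonatti and D\'iaz \cite{BD} and from \cite{MY}, where the set is found by perturbing many pieces of a nonlinear system independently. Such perturbations are unavailable in a finite-dimensional family. The principle that nontrivial fibres force a projection to be locally uniform derives from the work of Hochman \cite{Ho} and Wu \cite{Wu}; it is used in \cite{LPZ}, and related projection theorems appear in \cite{CSWZ}. We prove the form which we need directly, using entropy with Gaussian smoothing as in \cite{BV}. The last step of Proposition \ref{pr:rank} is the self-correction argument of \cite{BLR}.

The article is organised as follows. In \S\ref{se:prelim} we collect facts about transversality, entropy and random matrix products. In \S\ref{se:core} we prove a general criterion for stable interior, Theorem \ref{th:core}. In \S\ref{se:main} we verify its hypotheses and deduce the results stated above.

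\section{Preliminaries}\label{se:prelim}

Logarithms and entropies are to base $2$. We write $\Sigma=\I^{\mathbb N}$, $\sigma$ for the shift on finite or infinite words, $w|_k$ for the prefix of $w$ of length $k$, and $[w]\subset\Sigma$ for the cylinder defined by $w$.

\subsection{Linear families}
A \emph{linear family} consists of contractions $A_i\in\GL_d(\R)$ and linear maps $T_i\colon\R^D\to\R^d$. For $t\in\R^D$ it defines the IFS $f_i^t(x)=A_ix+T_it$. The \emph{standard family} has $D=dm$ and $T_it=t_i$. For $w=w_1\cdots w_n$ put $A_w=A_{w_1}\cdots A_{w_n}$, $f_w^t=f^t_{w_1}\circ\cdots\circ f^t_{w_n}$ and $g^t_w=(f^t_w)^{-1}$. Then $f_w^t(x)=A_wx+T_wt$, where
\[T_w=\sum_kA_{w|_{k-1}}T_{w_k}.\]
This formula also defines $T_\omega$ for $\omega\in\Sigma$, and the norms of all these maps are uniformly bounded. The coding map is $\pi_t(\omega)=T_\omega t$.

The family is \emph{transversal} if there is $c_0>0$ such that $|(T_w-T_{w'})^*\xi|\geq c_0|\xi|$ for all $\xi\in\R^d$ and all words $w,w'$ of equal, possibly infinite, length with $w_1\neq w_1'$. The following is well known.

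\begin{lemma}\label{le:trans}
If $\|A_i\|+\|A_j\|<1$ whenever $i\neq j$, the standard family is transversal.
\end{lemma}
\begin{proof}
Let $w_1=i$, $w_1'=j$ and $|\xi|=1$. Define $\delta\in(\R^d)^\I$ by $\delta_i=(1-\|A_i\|)\xi$, $\delta_j=-(1-\|A_j\|)\xi$ and $\delta_k=0$ otherwise. Every $f_k^\delta$ maps the unit ball into itself, so $\langle\xi,(T_w-T_{w'})\delta\rangle\geq2(1-\|A_i\|-\|A_j\|)$.
\end{proof}

We call a linear family \emph{admissible} if it is transversal, satisfies \eqref{eq:super} and has $\max_i\|A_i\|\leq1/2$. For such a family define $a>0$ and $\beta\geq\alpha\geq1$ by
\[2^a=\sum_i|\det A_i|,\qquad2^{-\alpha}=\max_i\|A_i\|,\qquad2^\beta=\max_i\|A_i^{-1}\|.\]
Let $\bp$ be the Bernoulli measure with weights $p_i=2^{-a}|\det A_i|$, let $p_w=\bp([w])$, and put $\mu_t=(\pi_t)_*\bp$.

\subsection{Densities and fibre measures}
Fix an admissible family and a closed unit cube $U\subset\R^D$. Constants $C,c>0$ depend only on these. The operator
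\[\LL_t\psi=2^{-a}\sum_i\psi\circ g_i^t\]
describes the action of $\sum_ip_i(f_i^t)_*$ on densities. Let $\phi_0$ be the probability density proportional to $\exp(-\sqrt{1+|y|^2})$ and put $\phi_n(t,\cdot)=\LL_t^n\phi_0$. For a function $\psi(t,y)$ which is smooth in $t$, write
\[\|\psi\|_*=\max_{|\gamma|\leq D}\sup_{t\in U}\Big(\|\partial_t^\gamma\psi(t,\cdot)\|_{L^2}+\int|y|\,|\partial_t^\gamma\psi(t,y)|\,dy\Big).\]

\begin{lemma}\label{le:l2}
If $\int\psi(t,y)\,dy=0$ for all $t\in U$, then $\|\LL_t^n\psi(t,\cdot)\|_{L^2(U\times\R^d)}\leq C2^{-cn}\|\psi\|_*$.
\end{lemma}
\begin{proof}
Suppose first that $\psi$ does not depend on $t$. Choose an integrable $\chi\geq0$ with $\chi\geq1$ on $U$ and $\hat\chi$ compactly supported. By Plancherel's theorem the square of the norm is at most a constant times
\[\sum_{w,w'\in\I^n}p_wp_{w'}\int\big|\hat\chi((T_w-T_{w'})^*\xi)\,\hat\psi(A_w^*\xi)\,\hat\psi(A_{w'}^*\xi)\big|\,d\xi.\]
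Note that $\sum_{|v|=k}p_v^2/|\det A_v|=2^{-ak}$. The terms with $w=w'$ therefore contribute at most $C2^{-an}\|\psi\|_*^2$. If the longest common prefix $v$ of $w$ and $w'$ has length $k<n$, then by transversality the integrand vanishes unless $|A_v^*\xi|\leq C$. On that set both values of $\hat\psi$ are at most $C2^{k-n}\|\psi\|_*$, because $\hat\psi(0)=0$. These terms contribute at most $C\|\psi\|_*^2\sum_{k<n}2^{-ak}4^{k-n}$, as required.

In general, apply this case to $\partial_t^\gamma\psi(t',\cdot)$ for each $t'\in U$, and use the Sobolev inequality $\sup_U|F|^2\leq C\sum_{|\gamma|\leq D}\int_U|\partial^\gamma F|^2$ in the variable $t'$.
\end{proof}

Fix $b>1+\sup\{|T_wt|\colon t\in U,\ w\text{ a word}\}$, so that $\int_{|y|>b}\phi_n\,dy\leq C2^{-n}$. Applying the lemma to $\phi_1-\phi_0$ shows that for almost every $t$ the measure $\mu_t$ has a density $\phi(t,\cdot)$, and that
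\begin{equation}\label{eq:l1}
\|\phi_n-\phi\|_{L^1(U\times\R^d)}\leq C2^{-cn}.
\end{equation}
Let $\bp_{t,y}$ be the conditional measure of $\bp$ on the fibre $\pi_t^{-1}(y)$. It is given by
\begin{equation}\label{eq:fibre}
\bp_{t,y}([w])=2^{-a|w|}\phi(t,g^t_wy)/\phi(t,y).
\end{equation}
Conditioning $\bp_{t,y}$ on $[w]$ and deleting the prefix $w$ gives $\bp_{t,g^t_wy}$. Since $\pi_t(\sigma^n\omega)$ has law $\mu_t$, formula \eqref{eq:fibre} shows that $\bp_{t,\pi_t\omega}([\omega|_n])\to0$ in probability. Thus almost every fibre measure is non-atomic.

\begin{definition}
The family has \emph{rank at least $R$} if for almost every $t\in\R^D$ and $\mu_t$-almost every $y$ there is a subspace $\Theta\subset\R^D$ of codimension $R$ such that $\Var_{\omega\sim\bp_{t,y}}\langle\xi,T_\omega\delta\rangle>0$ for all $\xi\neq0$ and $\delta\notin\Theta$.

When $R$ and an integer $M$ are understood, a probability measure $\nu$ on words is called \emph{$\kappa$-rich} if there is a subspace $\Theta$ of codimension $R$ such that $\Var_{v\sim\nu}\langle\xi,T_v\delta\rangle\geq\kappa$ for all unit vectors $\xi$ and all $\delta\in[-1,1]^D$ with $\dist(\delta,\Theta)\geq2^{-M}$.
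\end{definition}

By compactness, if the rank is at least $R$ then for each $M$ almost every fibre measure is $\kappa$-rich for some $\kappa>0$. When $d=1$ the rank is at least $1$: take $\Theta=\ker(T_\omega-T_{\omega'})$ for two distinct points in the support of $\bp_{t,y}$.

For a probability measure $\nu$ on $\I^\ell$ and $w\in\I^\ell$, let $\nu^{w,k}$ be the law of $\sigma^kv$ when $v\sim\nu$ is conditioned on $v|_k=w|_k$. We write $\Xi_\kappa(\nu,w)$ for the proportion of $k\in\{0,\ldots,\ell-1\}$ for which $\nu^{w,k}$ is not $\kappa$-rich.

\subsection{Entropy and Gaussian smoothing}
We write $H$ for Shannon entropy, $h$ for differential entropy, $I$ for mutual information and $\mathsf D$ for relative entropy; see \cite{CT}. The Fisher information of a random vector with density $p$ is $\J=\E|\nabla\ln p|^2$. The letter $Z$ denotes a standard Gaussian vector in $\R^d$ independent of all other variables. Let $X,X'$ be bounded random vectors with $|X-X'|\leq\rho$. We use the following facts.
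\begin{enumerate}[(E1)]
\item If $\tau,\tau'$ take values in a set with $N$ elements, and the laws of $(\tau,V)$ and $(\tau',V')$ are within $\varsigma$ in total variation, then $|H(\tau|V)-H(\tau'|V')|\leq\varsigma\log N+2\sqrt\varsigma$. This follows by conditioning on the success of a maximal coupling.
\item For any $V$, the laws of $(V,X+sZ)$ and $(V,X'+sZ)$ are within $\rho/s$ in total variation.
\item We have $\frac{d}{ds}h(X+sZ)=s\J(X+sZ)/\ln2$ (de Bruijn's identity). The quantity $\J(X+sZ)$ is at most $d/s^2$, decreases with $s$, and does not decrease on average under conditioning.
\item If $\rho\leq s$ then $|h(X+sZ)-h(X'+sZ)|\leq C\rho/s$.
\end{enumerate}
To see (E4), take $s=1$ and let $p$ be the density of $X+Z$. Then $h(X'+Z)\leq-\E\log p(X'+Z)$. For $0\leq u\leq1$, a Gaussian change of measure and the Cauchy--Schwarz inequality give $\E|\nabla\ln p(X+Z+u(X'-X))|\leq e^{\rho^2/2}\sqrt d$. Integrating in $u$ gives one inequality, and the other follows by symmetry.

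\subsection{Random matrix products}
Let $d\geq2$ and let $(A_i)_{i\in\I}$ be proximal and strongly irreducible. The transposed and inverse tuples then have the same two properties; for proximality of the inverses one uses the theorem of Goldsheid and Margulis \cite{GM} that proximality depends only on the Zariski closure. Extend $\bp$ to $\I^{\mathbb Z}$ and consider the cocycle $A_{\omega_0}$ over $\sigma^{-1}$. The following statement collects classical results of Furstenberg and Guivarc'h--Raugi \cite[Chapter III]{BL} and of Oseledets \cite[Chapter 3]{Ar}. Here $\be\otimes\bn$ is the map $x\mapsto\langle\bn,x\rangle\be$.

\begin{theorem}\label{th:rmp}
There are unit vectors $\be_+,\bn_+$ depending on $(\omega_k)_{k\geq1}$ and $\be_-,\bn_-$ depending on $(\omega_k)_{k\leq0}$, defined up to sign, with the following properties.
\begin{enumerate}[(i)]
\item The projections onto the top and bottom spaces of the Oseledets splitting are multiples of $\be_+\otimes\bn_-$ and $\be_-\otimes\bn_+$ respectively. The vector $\be_+(\omega)$ is parallel to $A_{\omega_1}\be_+(\sigma\omega)$, and $\bn_+(\omega)$ is parallel to $(A_{\omega_1}^*)^{-1}\bn_+(\sigma\omega)$.
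\item Each of the four vectors lies in any given proper subspace with probability zero.
\item Almost surely, every limit point of the products $A_{\omega_0}^{-1}\cdots A_{\omega_{-n}}^{-1}$, normalised to have norm one, has image $\R\be_-$.
\end{enumerate}
\end{theorem}

\section{A criterion for stable interior}\label{se:core}

\subsection{The core technical result}

\begin{theorem}\label{th:core}
Suppose that an admissible linear family satisfies one of the following conditions:
\begin{enumerate}[(I)]
\item $d=1$ and all the $A_i$ are equal;
\item the family has rank at least $R$ for some integer $R>d+\log m$.
\end{enumerate}
Then $(f_i^t)_{i\in\I}$ has stably nonempty interior for almost every $t\in\R^D$.
\end{theorem}

In case (I) we put $R=1$, so that the rank is at least $R$ in both cases.

\subsection{Further preliminary results}
The first lemma concerns a single scale. Suppose that sharpening a noisy observation of $X-T\tau$ teaches us almost nothing about $\tau$, for a variety of maps $T$. Then either $\tau$ is already partly known, or $X$ is locally almost uniform.

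\begin{lemma}\label{le:shear}
For every $\varepsilon>0$ there is $\theta>0$ such that, for every $\kappa>0$ and all sufficiently large $\lambda$, there is $\eta>0$ with the following property. Let $\tau$ take finitely many values in $[0,1]^D$, let $X$ be a bounded random vector in $\R^d$, and let $T=T_v$ for a random word $v$ of fixed length independent of $(\tau,X)$. Suppose that for some set $\Delta\subset\R^D$:
\begin{enumerate}[(i)]
\item $\Var\langle\xi,T\delta\rangle\geq\kappa$ for all unit vectors $\xi$ and all $\delta\in[-1,1]^D\setminus\Delta$;
\item $H(\tau\mid v,X-T\tau+2\lambda Z)-H(\tau\mid v,X-T\tau+\lambda Z)\leq\eta$;
\item for each $s\in[\lambda,2\lambda]$, if $\tau'$ is a conditionally independent copy of $\tau$ given $X+sZ$, then $\PP(\tau'-\tau\in\Delta)\leq\theta$.
\end{enumerate}
Then $\lambda^2\J(X+2\lambda Z)\leq\varepsilon$.
\end{lemma}

\begin{proof}
By (E3) and (ii) there is $s\in[\lambda,2\lambda]$ with
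\begin{equation}\label{eq:fish}
s^2\big(\J(X-T\tau+sZ\mid v,\tau)-\J(X-T\tau+sZ\mid v)\big)\leq C\eta.
\end{equation}
Put $y=X/s+Z$, let $p_\tau(y)$ be the joint density of $(\tau,y)$, and let $S_\tau=\nabla\ln p_\tau$. For fixed $T$ let $Q_T$ be the law of $(\tau,y,\tau')$, where $\tau'$ is a conditionally independent copy of $\tau$ given $y-T\tau/s$. Thus, given $(\tau,y)$, the probability of $\tau'$ is proportional to $p_{\tau'}(y+T(\tau'-\tau)/s)$. The left side of \eqref{eq:fish} is the mean conditional variance of $S_\tau(y)$ given $v$ and $y-T\tau/s$. Writing $\delta=\tau'-\tau$, we obtain
\begin{equation}\label{eq:score}
\E_T\,\E_{Q_T}\big|S_\tau(y)-S_{\tau'}(y+T\delta/s)\big|^2\leq C\eta.
\end{equation}

Let $K(\tau,y)=\E[e^{2|Z|}\mid\tau,y]$, which has bounded mean. We have
\[p_\tau(y+z)/p_\tau(y)=e^{-|z|^2/2}\,\E[e^{-\langle z,Z\rangle}\mid\tau,y].\]
For $|z|\leq1$ this ratio lies between $1/(2K)$ and $K$, and the third derivatives of $\ln p_\tau$ at $y+z$ are bounded by $CK^2$. Moreover $\nabla S_\tau(y)=\operatorname{Cov}(Z\mid\tau,y)-\mathrm{Id}$. Since $|T\delta/s|\leq C/\lambda\leq1$, the law $Q_0$ corresponding to $T=0$ satisfies
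\[dQ_0/dQ_T\leq2K(\tau',y)\,\E[K\mid y].\]
Let $\Omega$ be the event that the right side is at most $\Lambda$ and $\delta\notin\Delta$. By (iii) we may choose $\Lambda$ and $\theta$, depending only on $\varepsilon$, so that $Q_0(\Omega)\geq1-\varepsilon/(2d)$.

Put $B=\nabla S_{\tau'}(y)$. On $\Omega$, Taylor's theorem gives
\[\big|S_{\tau'}(y+T\delta/s)-S_{\tau'}(y)-BT\delta/s\big|\leq C\Lambda^2\lambda^{-2},\]
while by (i) the variance of $BT\delta$ with respect to $T$ is at least $\kappa\|B\|^2$. Neither $S_\tau(y)$ nor $S_{\tau'}(y)$ depends on $T$, so \eqref{eq:score} yields
\[\E_{Q_0}\big[\|B\|^2\mathbf 1_\Omega\big]\leq C\kappa^{-1}(\Lambda\lambda^2\eta+\Lambda^4\lambda^{-2}).\]
This is as small as we wish if $\lambda$ is large and then $\eta$ is small. Finally, under $Q_0$ the pair $(\tau',y)$ has the law of $(\tau,y)$, and $-\operatorname{tr}B\leq d$ everywhere. Integration by parts gives $s^2\J(X+sZ\mid\tau)=-\E_{Q_0}\operatorname{tr}B\leq\varepsilon$, and the result follows from (E3).
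\end{proof}

We now apply the lemma at every step of a long word. Hypothesis (ii) will hold at most steps, simply because there is only a bounded amount to learn about a discretisation of $\tau$. We write $\lfloor Y\rfloor$ for the coordinatewise integer part of $Y$.

\begin{proposition}\label{pr:key}
For every $\varepsilon>0$ there is $\theta_*>0$ such that the following holds for all $M,K\geq1$ and $\kappa>0$, provided that $\ell$ is sufficiently large. Let $\tau\in[0,1)^D$, $X\in[0,1)^d$ and $w\in\I^\ell$ be random. Let $W$ be a finite-valued random variable which determines a probability measure $\nu_W$ on $\I^\ell$. Put $Y=A_w^{-1}(X-T_w\tau)$, and suppose that:
\begin{enumerate}[(a)]
\item $\E\,\mathsf D(\operatorname{law}(w\mid W,\tau,X)\,\|\,\nu_W)\leq K$;
\item $\E\,\Xi_\kappa(\nu_W,w)\leq\theta_*$;
\item if $\Pi\subset\R^D$ is an affine subspace of codimension $R$ which is a function of $(W,w,\lfloor Y\rfloor)$, then $\PP(\dist(\tau,\Pi)\leq2^{1-M})\leq\theta_*$.
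\end{enumerate}
Then $H(\lfloor Y\rfloor\mid W,w)\geq-\E\log|\det A_w|-\varepsilon\ell$.
\end{proposition}

\begin{proof}
Let $\varepsilon_1$ be a small multiple of $\varepsilon$, let $\theta<1$ be given by Lemma \ref{le:shear} for $\varepsilon_1$, and put $\theta_*=\varepsilon_1\theta$. We choose in turn a large $\lambda$, the corresponding $\eta$ for the constant $\kappa/2$, a small $\zeta$, a large integer $L$, and finally $\ell$. Let $\bar\tau$ be the result of rounding $\tau$ down to the grid of mesh $\zeta$. Write
\[\F_k=(W,w|_k),\qquad X_k=A_{w|_k}^{-1}(X-T_{w|_k}\tau),\qquad v_k=w_{k+1}\cdots w_{k+L}.\]
Averages over $k$ are taken over $1\leq k\leq\ell-L$; the remaining indices are negligible.

Put $P_k=X_k-T_{v_k}\tau$ and
\[e_k=H(\bar\tau\mid\F_{k+L},P_k+\lambda Z),\qquad e_k'=H(\bar\tau\mid\F_{k+L},P_k+2\lambda Z).\]
We have $|A_{w_k}P_k-P_{k-1}|\leq C2^{-L}$ and $\|A_{w_k}\|\leq1/2$. Applying $A_{w_k}$ to $P_k+2\lambda Z$ and adding suitable independent Gaussian noise therefore produces $P_{k-1}+\lambda Z$, up to an error of at most $C2^{-L}$. By (E1) and (E2), $e_k'\leq e_{k-1}+o(1)$ as $L\to\infty$. Since $0\leq e_k\leq H(\bar\tau)$, the average of $e_k'-e_k$ is arbitrarily small when $L$ and then $\ell$ are large.

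By (a), the chain rule and Pinsker's inequality, the law of $(\tau,X,v_k)$ given $\F_k$ is on average within $\sqrt{LK/(\ell-L)}$ in total variation of a product law. In this product law $v_k$ is replaced by an independent word $v$, distributed as the first $L$ letters under $\nu_W^{w,k}$. Replacing $T_v\tau$ by $T_v\bar\tau$ costs a further $C\zeta$ in total variation, by (E2). Let $\mathcal D_k\geq0$ be the left side of Lemma \ref{le:shear}(ii) for $(\bar\tau,X_k,v)$, computed conditionally on $\F_k$. By (E1) the average of $\E\mathcal D_k$ is at most $\varepsilon_1\eta$, if the parameters are chosen as indicated. So hypothesis (ii) fails with average probability at most $\varepsilon_1$.

If $\nu_W^{w,k}$ is $\kappa$-rich, with associated subspace $\Theta$, then hypothesis (i) holds with $\kappa/2$ in place of $\kappa$ and with $\Delta=\{\delta\colon\dist(\delta,\Theta)<2^{-M}\}$. By (b) this happens outside an event of average probability at most $2\varepsilon_1$.

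To check (iii), let $s\in[\lambda,2\lambda]$ be any function of $\F_k$. The copy $\bar\tau'$ is a randomised function of $(\F_k,X_k+sZ)$. Now $X_k=A_{\sigma^kw}Y+T_{\sigma^kw}\tau$ is within $C$ of $A_{\sigma^kw}\lfloor Y\rfloor$. By (E2), up to an error $C/\lambda$ in total variation we may regard $\Pi=\bar\tau'+\Theta$ as a randomised function of $(W,w,\lfloor Y\rfloor)$. If $\bar\tau'-\bar\tau\in\Delta$ then $\dist(\tau,\Pi)\leq2^{1-M}$. By (c) this has probability at most $\theta_*+C/\lambda\leq2\varepsilon_1\theta$, so (iii) fails with probability at most $2\varepsilon_1$.

Lemma \ref{le:shear}, together with the trivial bound in (E3), now shows that the average of $\lambda^2\J(X_k+2\lambda Z\mid\F_k)$ is at most $C\varepsilon_1$. Put $\lambda'=2^{\beta+1}\lambda$ and $h_k=h(X_k+\lambda'Z\mid\F_k)$. For $i=w_{k+1}$ we have $A_iX_{k+1}=X_k-T_i\tau$, and the covariance of $\lambda'A_iZ$ dominates that of $2\lambda Z$. By (E4) and then (E3),
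\begin{align*}
h_{k+1}+\E\log|\det A_{w_{k+1}}|&\geq h(X_k+2\lambda Z\mid\F_{k+1})-C/\lambda\\
&\geq h_k-C\lambda^2\J(X_k+2\lambda Z\mid\F_k)-I(w_{k+1};\tau,X\mid\F_k)-C/\lambda.
\end{align*}
The mutual informations sum to at most $K$ by (a). Summing over $0\leq k<\ell$, and using $h_0\geq0$ and $h_\ell\leq H(\lfloor Y\rfloor\mid W,w)+O(1)$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:core}}
Fix $U$ as in \S\ref{se:prelim} and $\varepsilon_0>0$. The set of $t\in U$ for which the conclusion holds is relatively open, and we will show that its measure is at least $1-2\varepsilon_0$.

\stage{Groundwork: parameters and a Markov chain.}
We will choose, in this order, large integers $J$ and $M$, small numbers $\theta$ and $\kappa$, and a large integer $\ell$. The constants $C,c$, and those implicit in the notation $O(\ell)$, are independent of all these choices. Constants $C_J$ may depend on $J$. The terms $O(1)$ and $o(1)$ refer to the limit $\ell\to\infty$ with the other parameters fixed. Put
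\[\Phi=\phi_\ell,\qquad r=2^{-3\beta\ell},\qquad J_0=\lceil4\beta\rceil+1.\]
For each $t$ consider the Markov chain on $\R^d$ which moves from $y$ to $g_w^ty$, where $w\in\I^\ell$ is chosen with probability
\begin{equation}\label{eq:nu}
\nu_{t,y}(w)=2^{-a\ell}\,\Phi(t,g_w^ty)/\phi_{2\ell}(t,y).
\end{equation}
As functions of $(t,y)$, both $\ln\phi_n$ and $g^t_wy$ with $|w|=n$ are $C2^{\beta n}$-Lipschitz. Hence:
\begin{equation}\label{eq:slow}
\Phi,\ \phi_{2\ell}\text{ and }\nu_{t,y}(w)\text{ change by a factor }1+o(1)\text{ over distances at most }Cr.
\end{equation}

Let $\Xi_\kappa(t,y)=\sum_w\nu_{t,y}(w)\,\Xi_\kappa(\nu_{t,y},w)$. We claim that
\begin{equation}\label{eq:rich}
\lim_{\kappa\to0}\limsup_{\ell\to\infty}\int_{U\times\R^d}\Phi\,\Xi_\kappa=0.
\end{equation}
By \eqref{eq:l1} and \eqref{eq:fibre}, the measure $\Phi(t,y)\nu_{t,y}(w)\,dt\,dy$ is within $o(1)$ in total variation of the law of $(t,\pi_t\omega,\omega|_\ell)$, where $t$ is uniform and $\omega\sim\bp$. The conditional laws given $(t,y,w|_k)$ are therefore also close in mean, uniformly in $k$. For the second measure this conditional law is the truncation to $\ell-k$ letters of the fibre measure at $\pi_t(\sigma^k\omega)$. That fibre measure is $2\kappa$-rich with a probability which is independent of $k$ and tends to $1$ as $\kappa\to0$. The claim follows.

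\stage{First stage: the good set.}
Call $(t,y)\in U\times B(0,b+1)$ \emph{poor} if $\Xi_\kappa(t,y)>\theta$. Let $\psi$ be the product of $\Phi$ with a smooth cutoff which equals $1$ within distance $r$ of the poor points, vanishes beyond distance $2r$, and has derivatives of each order $k$ bounded by a constant times $r^{-k}$. By \eqref{eq:slow} we have $\Xi_{2\kappa}>\theta/2$ wherever $\psi>0$. By \eqref{eq:rich} we may choose $\kappa$ so that $\bar\psi(t):=\int\psi(t,y)\,dy$ is at most $\theta/2$ outside a set of $t$ of measure $\varepsilon_0/2$. Since $\|\psi-\bar\psi\phi_0\|_*\leq2^{O(\ell)}$, Lemma \ref{le:l2} provides an integer $J_1$, depending only on the family and $U$, with
\begin{equation}\label{eq:mix}
\|\LL^{J_1\ell}\psi-\bar\psi\,\phi_{J_1\ell}\|_{L^2(U\times\R^d)}\leq2^{-\ell}.
\end{equation}
Put $C_1=10(1+\sup_\omega\|T_\omega\|)$. Let $G_0$ be the set of $(t,y)\in U\times\R^d$ at which
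\begin{enumerate}[(G1)]
\item $|y|\leq b$ and $\Phi\geq2^{-\ell}$;
\item $\Phi/2\leq\phi_{2\ell}\leq2\Phi$;
\item $\mu_t(B(y,C_1r))\leq3\Phi\vol B(y,C_1r)$;
\item $\LL^{J_1\ell}\psi\leq\theta\Phi$.
\end{enumerate}
We write $G_0(t)$ for the section of $G_0$ at $t$, and similarly for other sets.

The set where (G1) fails has $\Phi$-measure at most $C2^{-\ell}$. Where (G2) fails, $\Phi\leq2|\phi_{2\ell}-\Phi|$. Where (G3) fails, $\Phi$ is at most the average of $|\phi-\Phi|$ over $B(y,C_1r)$, by \eqref{eq:slow}. Where (G4) fails and $\bar\psi\leq\theta/2$, we have $\theta\Phi\leq2|\LL^{J_1\ell}\psi-\bar\psi\Phi|$. By \eqref{eq:l1}, \eqref{eq:mix} and Markov's inequality there are thus a constant $c_1>0$, depending only on the family and $U$, and a Borel set $\mathcal T\subset U$ of measure at least $1-\varepsilon_0$ such that
\begin{equation}\label{eq:small}
\int_{\R^d\setminus G_0(t)}\Phi(t,y)\,dy\leq2^{-c_1\ell}\qquad(t\in\mathcal T).
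\end{equation}

Put $r'=2^{-\beta(J_1+4)\ell}$ and $u_0=\lceil\beta(J_1+5)\ell\rceil$. Let $G$ and $N_0$ be the closed subsets of $U\times\R^d$ on which the distance to $G_0$ is respectively at most $r'$ and at least $r'$. On $G$, and indeed within distance $5r$ of $G_0$, we have $\Phi/4\leq\phi_{2\ell}\leq4\Phi$.

We record the purpose of (G4). Start the chain at $y\in G(t)$ and choose $(t',y')\in G_0$ within $2r'$ of $(t,y)$. A path $v\in\I^{J_1\ell}$ which stays in $G(t)$ has probability at most $C2^{-aJ_1\ell}\Phi(t,g_v^ty)/\Phi(t,y)$. The point $(t',g_v^{t'}y')$ is within $r$ of $(t,g_v^ty)$, so if the latter is poor then $\Phi(t,g^t_vy)\leq2\psi(t',g_v^{t'}y')$. Summing over $v$ and using (G4),
\begin{equation}\label{eq:poor}
\PP(\text{the chain stays in $G(t)$ for $J_1$ steps and is then at a poor point})\leq C\theta.
\end{equation}

\stage{Second stage: a covering property.}
For $1\leq j\leq J$ define inductively the compact sets
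\[N_j=\Big\{(t,y)\in G\colon\nu_{t,y}\{w\colon g_w^ty\in N_{j-1}(t)\}\geq\tfrac1{2J}\Big\}.\]
Suppose that $t\in\mathcal T$ and $N_J(t)=\emptyset$. Let $S$ be the complement of $N_0(t)\cup\cdots\cup N_{J-1}(t)$. This is an open subset of the bounded set $G(t)$. On $N_j(t)$ we have $\Phi\leq8J\LL_t^\ell(\Phi\mathbf 1_{N_{j-1}(t)})$, so by \eqref{eq:small} the complement of $S$ has $\Phi$-measure at most $C_J2^{-c_1\ell}<1$. Hence $S$ is nonempty.

A point of $S$ belongs to none of $N_1(t),\ldots,N_J(t)$, so the chain leaves $S$ in one step with probability less than $1/2$. Therefore $S\subset\bigcup_{w\in\I^\ell}f^t_wS$, which implies that $S$ lies in the attractor.

This conclusion is stable. Keep $G(t)$, $N_0(t)$ and the weights $\nu_{t,y}$ fixed, but use the maps of a nearby IFS to define sets $\tilde N_j$. As the perturbation tends to zero, every limit of points of $\tilde N_j$ lies in $N_j(t)$, by induction on $j$. For small perturbations $\tilde N_J$ is therefore empty and a fixed closed ball in $S$ avoids all the $\tilde N_j$. The argument above places this ball in the perturbed attractor.

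It remains to prove that $\mathcal T'=\{t\in\mathcal T\colon N_J(t)\neq\emptyset\}$ has measure less than $\varepsilon_0$. Suppose not. Choose $Y_0=x(t)\in N_J(t)$ measurably, let $t$ be uniform on $\mathcal T'$, and run the chain for $J$ steps. Denote the successive words by $w^1,\ldots,w^J$, the positions by $Y_1,\ldots,Y_J$, and the resulting probability measure by $\PP$. The event
\[\mathcal E=\{Y_j\in N_{J-j}(t)\text{ for }0\leq j\leq J\}\]
has probability at least $(2J)^{-J}$ given any $t$. On $\mathcal E$ we have $Y_j\in G(t)$ for $j<J$, while $Y_J\in N_0(t)$ and $|Y_J|\leq2^{O(\ell)}$.

\stage{Third stage: the orbit says little about $t$.}
In this stage entropies are computed under $\QQ_0=\PP(\,\cdot\mid\mathcal E)$. Write $[x]_u$ for the dyadic cube of side $2^{-u}$ containing $x$. Let $j_0=\lfloor\alpha J/(10\log m)\rfloor$ in case (I) and $j_0=J_1$ in case (II). For large $J$ we have $j_0\geq J_1$ in both cases. Put
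\[w=w^{j_0+1}\cdots w^J,\qquad n=(J-j_0)\ell,\qquad u_1=\lfloor\alpha(J-J_0-j_0)\ell\rfloor,\]
so that $u_1=\alpha n-O(\ell)$. Let $V=(w,[Y_J]_{u_0+\lceil\alpha\ell\rceil})$ in case (I) and $V=(w,[Y_J]_{u_1})$ in case (II). We claim that for some $\gamma\in(0,1)$ independent of $J$,
\begin{equation}\label{eq:budget}
I(t;V)\leq(R-4\gamma)u_1+O(\ell).
\end{equation}
In case (II) this holds because $H(V)\leq n\log m+du_1+O(\ell)$ and $R>d+\log m$.

In case (I) we have $\log m=\alpha+a$ and $I(t;V)\leq I(t;w)+O(\ell)$. Put $k=j_0\ell$. By transversality and a union bound, outside a set of $t$ of measure $Cm^{-k}$ we have $|T_vt-T_{v'}t|>2^{-\alpha k}m^{-3k}$ for all distinct $v,v'\in\I^k$. Since $t$ has density $O(1)$ under $\QQ_0$, this exceptional set contributes $o(1)$ to the entropies below. Now $t$ determines $Y_0$, and $(t,w)$ determines $Y_{j_0}$ to within $C2^{-\alpha(n-\ell)}$, which is less than $m^{-3k}$. As $Y_0=T_vt+A_vY_{j_0}$ with $v=w^1\cdots w^{j_0}$, it follows that $(t,w)$ determines $v$ for non-exceptional $t$. By \eqref{eq:nu}, (G1) and (G2), each path has $\QQ_0$-probability at most $2^{-aJ\ell+O(\ell)}$ given $t$. Hence $H(w\mid t)\geq aJ\ell-O(\ell)$, and
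\[I(t;w)\leq(\alpha+a)n-aJ\ell+O(\ell)=\alpha n-aj_0\ell+O(\ell).\]
This proves \eqref{eq:budget}, since $j_0$ is proportional to $J$.

\stage{Fourth stage: a scale at which $t$ is undetermined.}
We have $H([t]_{u_1})\geq Du_1-O(1)$ and $u_0=O(\ell)$. We may therefore fix $J$ so large that
\[H([t]_{u_1}\mid[t]_{u_0},V)\geq(D-R+3\gamma)u_1.\]
Let $\theta_*$ be given by Proposition \ref{pr:key} for $\varepsilon=c_1/(2J)$. By the chain rule there is an integer $u\in[u_0,u_1]$ with
\[H([t]_{u+M}\mid[t]_u,V)\geq(D-R+2\gamma)M.\]
Let $\mathcal E'$ be the event that the cube $[t]_{u+M}$ has conditional $\QQ_0$-probability at most $2^{-(D-R+\gamma)M}$ given $([t]_u,V)$. The left side above is at most $(D-R+\gamma)M+DM\QQ_0(\mathcal E')+1$, so $\QQ_0(\mathcal E')\geq\gamma/(2D)$ when $M$ is large. From now on we work with $\QQ=\PP(\,\cdot\mid\mathcal E\cap\mathcal E')$. We have conditioned on an event of probability at least $p_0=(2J)^{-J}\gamma/(2D)$. If $\mathcal C$ is a collection of at most $N$ cubes which is a function of $([t]_u,V)$, then
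\begin{equation}\label{eq:guess}
\QQ([t]_{u+M}\in\mathcal C)\leq2D\gamma^{-1}N\,2^{-(D-R+\gamma)M}.
\end{equation}

Put $j_1=J-\lfloor(u-u_0)/(\alpha\ell)\rfloor$ in case (I), where $\alpha=\beta$, and $j_1=J$ in case (II). In both cases $j_0<j_1\leq J$ and
\begin{equation}\label{eq:j1}
2^{\beta(J-j_1)\ell-u}\leq2^{-u_0}.
\end{equation}
Since $Y_j=f^t_{w^{j+1}\cdots w^J}(Y_J)$, the pair $([t]_u,V)$ determines each $Y_j$ with $j_0\leq j\leq j_1$ to within $C2^{-u}$.

\stage{Fifth stage: a lower bound for the entropy of the orbit.}
Fix $j$ with $j_0\leq j<j_1$. We apply Proposition \ref{pr:key}, with $\kappa/2$ in place of $\kappa$, to the word $w^{j+1}$ and the variable
\[W=\big([t]_u,[Y_{j_0}]_u,w^{j_0+1},[Y_{j_0+1}]_u,\ldots,w^j,[Y_j]_u\big).\]
Let $t_W$ and $y_W$ be the lowest corners of $[t]_u$ and $[Y_j]_u$. Take $\tau=2^u(t-t_W)$, $X=2^u(Y_j-y_W)$ and $\nu_W=\nu_{t_W,y_W}$. Then $Y=2^u(Y_{j+1}-g^{t_W}_{w^{j+1}}y_W)$. Given $(W,w^{j+1})$, each of $\lfloor Y\rfloor$ and $[Y_{j+1}]_u$ determines the other up to $2^d$ choices.

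Since $\mathsf D(\QQ\|\PP)\leq\log(1/p_0)$, the chain rule gives, for every $0\leq i<J$,
\begin{equation}\label{eq:kl}
\E_\QQ\,\mathsf D\big(\operatorname{law}_\QQ(w^{i+1}\mid t,w^1,\ldots,w^i)\,\|\,\nu_{t,Y_i}\big)\leq\log(1/p_0).
\end{equation}
Together with \eqref{eq:slow} and convexity this proves (a), with $K=1+\log(1/p_0)$.

For (c), observe that $(W,w^{j+1},\lfloor Y\rfloor)$ takes at most $C_J$ values given $([t]_u,V)$. The $2^{1-M}$-neighbourhood of an affine subspace of codimension $R$ meets at most $C2^{(D-R)M}$ of the dyadic subcubes of $[0,1)^D$ of side $2^{-M}$. By \eqref{eq:guess} the probability in (c) is at most $C_J2^{-\gamma M}$, and we fix $M$ so that this is less than $\theta_*$.

For (b), we have $\Xi_{\kappa/2}(\nu_W,w^{j+1})\leq\Xi_\kappa(\nu_{t,Y_j},w^{j+1})$ by \eqref{eq:slow}. Since $j\geq J_1$, \eqref{eq:poor} and the definition of a poor point bound the $\QQ$-expectation of the right side by $C\theta/p_0$. We fix $\theta$ so that this is less than $\theta_*$. The proposition now gives
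\begin{equation}\label{eq:sat}
H([Y_{j+1}]_u\mid W,w^{j+1})\geq-\E\log|\det A_{w^{j+1}}|-\varepsilon\ell-O(1).
\end{equation}

By \eqref{eq:kl}, \eqref{eq:nu} and (G2) we also have, for $0\leq i<J$,
\begin{equation}\label{eq:words}
H(w^{i+1}\mid t,w^1,\ldots,w^i)\geq a\ell+\E\log\frac{\Phi(t,Y_i)}{\Phi(t,Y_{i+1})}-O(1).
\end{equation}
Write $w=w'w''$ with $w'=w^{j_0+1}\cdots w^{j_1}$, and define
\[\Gamma=\big(w,([Y_j]_u)_{j_0<j\leq j_1}\big),\qquad q=2^{-an}|\det A_{w'}|\,\frac{\Phi(t,Y_J)}{\Phi(t,Y_{j_0})}.\]
Revealing the entries of $\Gamma$ in chronological order and adding \eqref{eq:sat} and \eqref{eq:words}, we obtain
\begin{equation}\label{eq:lower}
H(\Gamma\mid[t]_u,[Y_{j_0}]_u)+\E\log q\geq-\tfrac12c_1\ell-O(1).
\end{equation}

\stage{End: an upper bound for the same quantity.}
Fix values of $[t]_u$ and $[Y_{j_0}]_u$. Choose $t^\circ\in\mathcal T\cap[t]_u$ and $y^\circ\in[Y_{j_0}]_u$. Call a value of $w$, or of $\Gamma$, \emph{possible} if it occurs on $\mathcal E$ together with these two cubes. We claim that
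\begin{equation}\label{eq:frost}
\sum_{w\text{ possible}}p_w\leq C_J\,\Phi(t^\circ,y^\circ)\,2^{-du}.
\end{equation}
Let $\omega\sim\bp$, and label its successive blocks of length $\ell$ by $j_0+1,j_0+2,\ldots$. Put $j_*=J-J_0$. Let $y_{j_*}$ be uniformly distributed in the ball of radius $r$ about $\pi_{t^\circ}(\sigma^{(j_*-j_0)\ell}\omega)$. For $j_0\leq j<j_*$ let $y_j$ be the image of $y_{j+1}$ under the map $f_v^{t^\circ}$, where $v$ is block $j+1$.

Suppose that $\omega$ begins with a possible word, arising from a path $(t,(Y_j))$. Since $Y_{J-1}$ is bounded, the centre of the ball just mentioned is within $C2^{-u}+C2^{-\alpha(J_0-1)\ell}=o(r)$ of $Y_{j_*}$. Hence every $(t^\circ,y_j)$ with $j_0\leq j\leq j_*$ lies in the $5r$-neighbourhood $\hat G$ of $G_0$. Since $u\leq u_1$, we also have $|y_{j_0}-y^\circ|\leq C2^{-u}$.

By (G3) and \eqref{eq:slow}, the density of $y_{j_*}$ is at most $C\Phi$ on $\hat G(t^\circ)$. Passing from $y_{j+1}$ to $y_j$ acts on densities by $\LL^\ell_{t^\circ}$, and $\LL^\ell\Phi\leq4\Phi$ on $\hat G$. On the event that every $y_j$ lies in $\hat G(t^\circ)$, the point $y_{j_0}$ therefore has density at most $C_J\Phi$. This proves \eqref{eq:frost}.

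Now fix a possible $w$, and let $Q$ range over the corresponding values of $[Y_{j_1}]_u$. The sets $g^{t^\circ}_{w''}Q$ are disjoint and have volume $2^{-du}/|\det A_{w''}|$. By \eqref{eq:j1}, every point of $\{t^\circ\}\times g^{t^\circ}_{w''}Q$ is within $C2^{-u_0}=o(r')$ of the corresponding endpoint $(t,Y_J)\in N_0$. These sets thus avoid $G_0(t^\circ)$, and \eqref{eq:slow} and \eqref{eq:small} give
\[\sum_Q\sup\Phi(t,Y_J)\leq C\,2^{du}\,|\det A_{w''}|\,2^{-c_1\ell},\]
where each supremum is over the paths with the given $w$ and $Q$. Each pair $(w,Q)$ arises from at most $C_J$ possible values of $\Gamma$. As $2^{-an}|\det A_{w'}||\det A_{w''}|=p_w$, we deduce from \eqref{eq:frost} that
\[\sum_{\Gamma\text{ possible}}\sup q\leq C_J2^{-c_1\ell}.\]
By Jensen's inequality the left side of \eqref{eq:lower} is therefore at most $-c_1\ell+O(1)$. For large $\ell$ this contradicts \eqref{eq:lower}, and Theorem \ref{th:core} is proved. \qed

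\section{Proofs of the principal results}\label{se:main}

\subsection{Preparation}
In this subsection $d\geq2$, the tuple $(A_i)_{i\in\I}$ satisfies the hypotheses of Theorem \ref{th:main}, and we consider the standard family. It is admissible by Lemma \ref{le:trans}. We must show that its rank is large.

\begin{lemma}\label{le:field}
For almost every $t$ the following holds. Let $y\mapsto\W(y)$ be a measurable field of subspaces of $\Hom(\R^k,\R^d)$ such that $A_{\omega_1}\W(\pi_t\sigma\omega)\subset\W(\pi_t\omega)$ for $\bp$-almost every $\omega$. Then equality holds almost surely, and for $\mu_t$-almost every $y$ the space $\W(y)$ is invariant under left multiplication by every $d\times d$ matrix.
\end{lemma}

\begin{proof}
We first show that $\langle\bn_+(\omega'),\be_+(\omega)\rangle\neq0$ for almost every $t$, for $\mu_t$-almost every $y$, and for $(\bp_{t,y}\times\bp_{t,y})$-almost every $(\omega,\omega')$. For a unit cube $U$ define a measure on $\Sigma\times\Sigma$ by
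\[\varrho=\int_U\int\phi(t,y)^2\,(\bp_{t,y}\times\bp_{t,y})\,dy\,dt.\]
Let $v_1\neq v_1'$. Then $\varrho([v]\times[v'])$ is the integral over $t$ of the inner product of the densities of $(\pi_t)_*(\bp|_{[v]})$ and $(\pi_t)_*(\bp|_{[v']})$. By Lebesgue differentiation, Fatou's lemma and transversality,
\[\varrho([v]\times[v'])\leq C\liminf_{s\to0}s^{-d}\int_{[v]\times[v']}\vol\{t\in U\colon|T_\omega t-T_{\omega'}t|\leq s\}\,d(\bp\times\bp)\leq Cp_vp_{v'}.\]
So $\varrho$ is absolutely continuous with respect to $\bp\times\bp$ on $\{\omega_1\neq\omega_1'\}$. For such pairs the assertion follows from Theorem \ref{th:rmp}(ii). It extends to all pairs with $\omega\neq\omega'$ on deleting the common prefix, by Theorem \ref{th:rmp}(i) and \eqref{eq:fibre}. The diagonal is null because the fibre measures are non-atomic.

Fix such a $t$. The dimensions of $\W(\pi_t\omega)$ and $\W(\pi_t\sigma\omega)$ have the same law, so the inclusion is an equality. By Oseledets' theorem applied to this equivariant sub-bundle, $\W(\pi_t\omega)$ is the direct sum of its intersections with the Oseledets spaces of $\Hom(\R^k,\R^d)$. It is therefore invariant under $\be_+\otimes\bn_-$ and $\be_-\otimes\bn_+$. It does not depend on $(\omega_j)_{j\leq0}$, so by Theorem \ref{th:rmp}(ii) it is invariant under $\be_+(\omega)\otimes\bn$ and $\be\otimes\bn_+(\omega)$ for all vectors $\be,\bn$. Taking $\omega,\omega'$ in the same fibre as above, we see that $\W(y)$ is invariant under
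\[(\be\otimes\bn_+(\omega'))(\be_+(\omega)\otimes\bn)=\langle\bn_+(\omega'),\be_+(\omega)\rangle\,\be\otimes\bn.\]
These maps span all matrices.
\end{proof}

\begin{proposition}\label{pr:rank}
The standard family has rank at least $dm-d-1$.
\end{proposition}

\begin{proof}
Fix a typical $t$, and let $\W(y)$ be the span of the maps $T_\omega-T_{\omega'}$ for $\omega,\omega'$ in the support of $\bp_{t,y}$. This field satisfies the hypothesis of Lemma \ref{le:field}. Hence $\W(y)$ consists of all linear maps vanishing on a certain subspace $\Theta(y)\subset\R^{dm}$. We have $\Theta(\pi_t\omega)=\Theta(\pi_t\sigma\omega)$, so $\Theta$ is almost surely constant by ergodicity. If $\delta\notin\Theta$ and $\xi\neq0$ then $\langle\xi,T_\omega\delta\rangle$ is not constant on the support of $\bp_{t,y}$, and so has positive variance. It suffices to prove that $\dim\Theta\leq d+1$.

Let $\delta\in\Theta$. There is a bounded measurable function $F$ on $\Omega=\{\phi(t,\cdot)>0\}$ with $F(\pi_t\omega)=\pi_\delta\omega$ almost surely. We extend it by zero to $\R^d$. For every word $v$,
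\begin{equation}\label{eq:conj}
F(f_v^ty)=A_vF(y)+T_v\delta\qquad\text{for almost every }y\in\Omega.
\end{equation}

\stage{First stage: difference quotients of $F$ are bounded in probability.}
Let $0<\rho<1$ and $\omega\sim\bp$. Let $v$ be the shortest prefix of $\omega$ with $\|A_v^{-1}\|\geq1/\rho$, so that $B_\rho=\rho A_v^{-1}$ has norm in $[1,2^\beta]$. Put $x=\pi_t\omega$ and $y=\pi_t(\sigma^{|v|}\omega)$. Then $y$ has law $\mu_t$ and is independent of $v$. Let $z$ be independent and uniform in the unit ball. By continuity of translation in $L^1$, the point $y+\varepsilon B_\rho z$ lies in $\Omega$ with probability tending to $1$ as $\varepsilon\to0$, uniformly in $\rho$. When it does, \eqref{eq:conj} gives
\begin{equation}\label{eq:diff}
\Delta:=F(x+\varepsilon\rho z)-F(x)=A_v\big(F(y+\varepsilon B_\rho z)-F(y)\big).
\end{equation}
Now $|A_v^*\bn_+(\omega)|=1/|(A_v^*)^{-1}\bn_+(\sigma^{|v|}\omega)|$, and $\bn_+(\sigma^{|v|}\omega)$ is independent of $v$. By Theorem \ref{th:rmp}(ii), the variable $|A_v^*\bn_+(\omega)|/\rho$ is bounded in probability, uniformly in $\rho$. Since $F$ is bounded, it follows that $|\langle\bn_+(\omega),\Delta\rangle|\leq N\rho$ with probability as close to $1$ as we wish, if $\varepsilon$ is small and $N$ is large.

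The span of the essential range of $\bn_+$ under $\bp_{t,x}$ is an equivariant field for the matrices $(A_i^*)^{-1}$, by the dimension argument in Lemma \ref{le:field}. Its orthogonal complement is a field of proper subspaces to which that lemma applies with $k=1$, and is therefore zero. Consequently, for large $k$, the vectors $\bn_+$ associated with $k$ independent samples from $\bp_{t,x}$ span $\R^d$, with a uniform lower bound, with probability close to $1$. But $\Delta$ depends only on $(x,z)$, so the preceding estimate applies to each sample. We conclude that for every $\eta>0$ there is $N$ such that $\PP(|\Delta|\leq N\rho)\geq1-\eta$ for all small $\varepsilon$ and all $\rho$. By \eqref{eq:diff},
\begin{equation}\label{eq:par}
\PP\big(F(y+\varepsilon B_\rho z)-F(y)\in B_\rho\overline{B(0,N)}\big)\geq1-2\eta.
\end{equation}

\stage{Second stage: $F$ locally preserves many families of parallel lines.}
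Take $\rho=2^{-k}$ with $k$ uniform in $\{1,\ldots,n\}$. Then $|v|\leq n$, and a given word $v$ arises for at most $\beta+1$ values of $k$. So the law of $v$ is at most $\beta+1$ times the law of a Bernoulli word of uniform length in $\{1,\ldots,n\}$. Let $B$ be a limit in law of $B_\rho$ along a sequence $n\to\infty$. By Theorem \ref{th:rmp}, $B$ has rank one and its image lies in any given proper subspace with probability zero. Since translation is continuous in measure, \eqref{eq:par} passes to the limit. Thus $F(y+\varepsilon Bz)-F(y)$ lies in the image of $B$ with probability tending to $1$ as $\varepsilon\to0$.

Along some sequence $\varepsilon_i\to0$ the same holds conditionally on almost every $B$. Choose $d+1$ such values of $B$ whose images are in general position. In these images choose nonzero vectors $e_0,\ldots,e_d$ of length at most $1/2$ with $e_0=e_1+\cdots+e_d$. For $y\sim\mu_t$ and $s$ uniform in $[-1,1]$ we then have
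\begin{equation}\label{eq:lines}
\PP\big(F(y+\varepsilon_ise_j)-F(y)\in\R e_j\big)\to1\qquad(0\leq j\leq d).
\end{equation}

\stage{Third stage: $F$ is a homothety.}
Write $y$ and $F$ in the basis $e_1,\ldots,e_d$. Since $\mu_t$ has a density, we can choose for each $i$ a coordinate cube of side $\varepsilon_i$ on which the normalised restriction of $\mu_t$ is within $o(1)$ of uniform in total variation, and on which \eqref{eq:lines} still holds. Rescale the variable $y$ so that this cube is $[0,1]^d$. In this paragraph and the next, ``most'' means all but a proportion which tends to zero as $i\to\infty$. Resampling a coordinate $y_j$ with $j\neq1$ leaves $F_1$ unchanged in most cases. Hence $F_1(y)=G(y_1)$ for most $y$, where $G$ is a bounded measurable function. Likewise $F_2$ is for most $y$ a function of $y_2$. Moving in the direction $e_0$ leaves $F_1-F_2$ unchanged in most cases. Fixing a suitable $y_2$, we find a function $g$ with
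\[G(x+s)-G(x)=g(s)\qquad\text{for most }(x,s)\in[0,\tfrac12]^2.\]

For every $u\in[0,\frac18]$, computing $G(x+u+s)$ in two ways shows that $G(x+u)-G(x)=g(s+u)-g(s)$ for most $(x,s)\in[0,\frac38]^2$, uniformly in $u$. So $G(x+u)-G(x)$ equals a constant $k(u)$ for most $x\in[0,\frac38]$. For large $i$ it follows that $k(u+u')=k(u)+k(u')$ whenever $u,u'\geq0$ and $u+u'\leq\frac18$. Being bounded, $k$ is linear. By Fubini's theorem $G$ agrees with an affine function on most of an interval of length $\frac18$.

Undoing the rescaling, we obtain $c\in\R$ such that $F_1(y)-cy_1$ is constant on a set of positive $\mu_t$-measure. Since $F(\pi_t\omega)-c\pi_t\omega=\pi_{\delta-ct}\omega$, the measure $\mu_{\delta-ct}$ charges an affine hyperplane. Among the affine subspaces of least dimension which it charges, finitely many have maximal mass. By self-affinity these are permuted by each $g_i^{\delta-ct}$, so by strong irreducibility they are points. A nonempty finite set permuted by an expanding map is a single point, say $x_0$. Hence $\delta_i=ct_i+(\mathrm{Id}-A_i)x_0$ for every $i\in\I$. Such vectors $\delta$ form a space of dimension at most $d+1$, as required.
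\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:line} and Corollary \ref{co:dich}}
Let $d\geq2$. The hypotheses of Theorem \ref{th:main} force $m>2^d\geq4$. By Proposition \ref{pr:rank} the rank is at least $R=dm-d-1$, and
\[R-d=d(m-2)-1\geq2m-5>\log m.\]
Case (II) of Theorem \ref{th:core} therefore proves Theorem \ref{th:main} for $d\geq2$.

Next consider any transversal linear family with $d=1$ which satisfies \eqref{eq:super}. As $w$ ranges over $\I^n$ the number $A_w$ takes at most $(n+1)^m$ values, while $\sum_w|A_w|$ grows exponentially. For large $n$ there are thus a number $A$ with $|A|\leq1/2$ and a set $\I'\subset\I^n$ such that $A_w=A$ for all $w\in\I'$ and $|A|\,\#\I'>1$. The linear family $(A_w,T_w)_{w\in\I'}$ is again transversal, so case (I) of Theorem \ref{th:core} applies to it. Its attractor is contained in that of the original system, and it varies continuously with that system. Hence the original family has stably nonempty interior for almost every $t$. With Lemma \ref{le:trans} this completes the proof of Theorem \ref{th:main}.

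The same argument proves Theorem \ref{th:line}(i) when $|r_i|+|r_j|<1$ for all $i\neq j$. If instead $|r_i|+|r_j|\geq1$ for some $i\neq j$, then the attractor of these two maps is equal to its convex hull. This is a nondegenerate interval unless their fixed points coincide, which happens only for $t$ in a hyperplane. For (ii), translate so that $0\in E$ and take $A_i=r_i$ and $T_it=\langle b_i,t\rangle$. Each $T_w$ is then represented by a point of the image of $E$ under the homothety indexed by $w_1$. These images are disjoint, so the family is transversal, and its attractor is $\{\langle t,x\rangle\colon x\in E\}$.

Finally we prove Corollary \ref{co:dich}. The systems with $\sum_i|\det A_i|<1$ form an open set, on which the upper box dimension is less than $d$. The systems with stably nonempty interior also form an open set. The condition $\sum_i|\det A_i|=1$ defines a null set. When $d\geq2$, almost every tuple generates a Zariski-dense subgroup of $\GL_d(\R)$, and so is strongly irreducible and, by \cite{GM}, proximal. Theorem \ref{th:main} and Fubini's theorem show that the union of the two open sets has full measure. \qed

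\end{document}
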